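\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rest}{{\restriction}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\gt}{{\mathfrak t}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}

\title{On ${\mathfrak p}(\kappa)<{\mathfrak t}(\kappa)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

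\begin{abstract}
For an uncountable cardinal $\kappa=\kappa^{<\kappa}$ we prove that
\[\gp(\kappa)<\kappa^{+\omega}\ \Rightarrow\ \gp(\kappa)=\gt(\kappa),\]
and that the bound is sharp: consistently
$\gp(\kappa)=\kappa^{+\omega}<\gt(\kappa)$. Starting with a measurable
cardinal we also force $\gp(\kappa)<\gt(\kappa)$ with $\gp(\kappa)$ regular.
Thus the Malliaris--Shelah theorem $\gp=\gt$ does not extend to any
uncountable regular cardinal.
\end{abstract}

\maketitle

\section{Introduction}
Rothberger \cite{Ro48} showed that the pseudo-intersection number $\gp$
equals the tower number $\gt$ when $\gp=\aleph_1$. Shelah \cite{Sh885}
obtained the same conclusion for $\gp=\aleph_2$ under ${\bf MA}_{\aleph_1}$,
and Malliaris and Shelah \cite{MaSh} then proved $\gp=\gt$ in ZFC. This
settles the matter on $\omega$ and leaves the question for the analogous
invariants of an uncountable cardinal $\kappa=\kappa^{<\kappa}$. Here Garti
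\cite{Ga} proved $\gp(\kappa)=\gt(\kappa)$ when $\gp(\kappa)=\kappa^+$ or
$\cf(2^\kappa)\le\kappa^{++}$. Fischer, Montoya, Schilhan and Soukup
\cite{FMSS} asked whether the equality always holds, and related the question
to gaps of slaloms.

We answer it, and find the first value of $\gp(\kappa)$ at which equality can
fail. Theorem \ref{zfc} says that
\[\gp(\kappa)<\kappa^{+\omega}\ \Rightarrow\ \gp(\kappa)=\gt(\kappa).\]
In particular the higher version of Shelah's theorem, where
$\gp(\kappa)=\kappa^{++}$, needs no forcing axiom. Our main result, Theorem
\ref{main}, gives over a model of GCH a cofinality preserving extension with
\[\gp(\kappa)=\lambda<\gt(\kappa)=2^\kappa=\lambda^+,\]
whenever $\lambda>\kappa$ either has cofinality below $\kappa$ or is
measurable. For example, $\gp(\omega_1)=\aleph_\omega<\gt(\omega_1)$ is
consistent relative to ZFC.

The singular case contradicts the assertion in \cite{FMSS} that $\gp(\kappa)$
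is always regular. In the arXiv version of that paper regularity is derived
from a dichotomy, whose proof treats a certain decreasing sequence of length
$\gp(\kappa)$ as a tower. The strong intersection property is verified there
by taking an index above fewer than $\kappa$ given ones, and for the whole
sequence this requires $\cf(\gp(\kappa))\ge\kappa$. Similarly, \cite{Ga}
announces $\cf(\gp(\kappa))>\kappa$, but the claim proved there is
$\cf(\gp(\kappa))\ne\kappa$.

Section 2 follows the plan, used in \cite{Sh885}, of refining a family to a
tower while keeping given sets positive. The obstruction met there, a peculiar
cut, disappears because eventual dominance on ${}^\kappa\kappa$ is well
founded, as in Galvin and Hajnal \cite{GaHa}. In Sections 3 and 4 we add
$\lambda$ Cohen-like subsets of $\kappa$ and diagonalize other families
without diagonalizing this one. For the preservation of such witnesses under
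Hechler forcing and under diagonalizations of the club filter see Baumgartner
and Dordal \cite{BaDo} and \cite{FMSS}; our notion of rejection is modelled on
the usual analysis of Hechler and Laver names. The new ingredient is that the
iteration is governed by a game, in which only finitely many coordinates are
at work at any moment.
\medskip

\noindent{\bf Notation}
\begin{enumerate}
\item Throughout, $\kappa$ is uncountable and $\kappa^{<\kappa}=\kappa$, so
$\kappa$ is regular.
\item ``Almost all'' means all but fewer than $\kappa$. The relations
$\subseteq^*$ and $<^*$ are understood accordingly, and $\gb(\kappa)$ is the
least size of a $<^*$-unbounded subset of ${}^\kappa\kappa$. We use these
notions on any set of size $\kappa$.
\item Forcing conditions will be sets, and a stronger condition is a subset.
Names carry dots, and $\chi$ is a sufficiently large regular cardinal.
\end{enumerate}

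\section{Equality below $\kappa^{+\omega}$}
The goal of this section is Theorem \ref{zfc}. The rest of the paper does not
depend on its proof.

\begin{definition}
\begin{enumerate}
\item A family $\cB\subseteq[\kappa]^\kappa$ has the {\em strong intersection
property} (SIP) if any fewer than $\kappa$ of its members have intersection of
size $\kappa$. A set $W$ is {\em $\cB$-positive} if $\cB\cup\{W\}$ has the
SIP.
\item A {\em pseudo-intersection} of $\cB$ is a set $A\in[\kappa]^\kappa$ with
$A\subseteq^*B$ for all $B\in\cB$. A {\em tower} is a $\subseteq^*$-decreasing
sequence with the SIP and no pseudo-intersection.
\item $\gp(\kappa)$ is the least size of a family with the SIP and no
pseudo-intersection, and $\gt(\kappa)$ is the least length of a tower.
\end{enumerate}
\end{definition}

We use the known facts that $\gt(\kappa)$ is regular and
$\kappa^+\le\gp(\kappa)\le\gt(\kappa)\le\gb(\kappa)\le 2^\kappa$; see
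\cite{Ga} and \cite[Lemma 31]{BFFM}.

\begin{lemma}
\label{chain}
Let $\langle A_i:i<\theta\rangle$ be $\subseteq^*$-decreasing with the SIP,
where $\theta<\gp(\kappa)$. Let $\cW$ be a family of fewer than $\gb(\kappa)$
sets which are positive for it. Then some pseudo-intersection of the $A_i$
meets every $W\in\cW$ in a set of size $\kappa$.
\end{lemma}

\begin{proof}
We may assume $\kappa\in\cW$. For $W\in\cW$ choose a pseudo-intersection
$u_W\subseteq W$ of the $A_i$, and put $x_W(\xi)=\min(u_W\setminus\xi)$.
Choose $h$ with $x_W<^*h$ for all $W$, and let $J_\xi=[\xi,h(\xi))$.

There are $\kappa$ pairs $(\xi,\Phi)$ in which $\Phi$ is a weakly
$\subseteq$-decreasing sequence of subsets of $J_\xi$ of length $<\kappa$.
Consider the following requirements on such a pair: ``$A_i\cap J_\xi$ is a
term of $\Phi$'' for $i<\theta$, and ``$\xi>\eta$'' for $\eta<\kappa$. Any
fewer than $\kappa$ of them can be met at every large $\xi$. So the sets they
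define have a pseudo-intersection. It gives an unbounded $P\subseteq\kappa$,
sequences $\langle\Phi_\xi(\nu):\nu<o_\xi\rangle$ for $\xi\in P$, and
functions $c_i:P\to\kappa$ such that, for each $i$,
\[A_i\cap J_\xi=\Phi_\xi(c_i(\xi))\quad\mbox{for almost all }\xi\in P.\]

Call $g:P\to\kappa$ a {\em bound} if $c_i<^*g$ for all $i$. Let $m_W(\xi)$ be
the least $\nu<o_\xi$ with $x_W(\xi)\notin\Phi_\xi(\nu)$, or $o_\xi$ if there
is none. Since $x_W(\xi)\in A_i\cap J_\xi$ for almost all $\xi$, each $m_W$ is
a bound. As $\cf(\kappa)>\omega$, the relation $<^*$ is well founded, so there
is a $<^*$-minimal bound $g$. Put
\[X=\bigcup_{\xi\in P}\big\{x\in J_\xi:x\in\Phi_\xi(\nu)\mbox{ for all }
\nu<\min(g(\xi),o_\xi)\big\}.\]
Then $X\subseteq^*A_i$ because $c_i<^*g$. By minimality, $g(\xi)\le m_W(\xi)$
for unboundedly many $\xi\in P$, and $x_W(\xi)\in X\cap W$ for almost all of
these.
\end{proof}

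\begin{definition}
For $\kappa\le\mu<\gp(\kappa)$, let $H(\mu)$ be the following statement. If
$\cB$ has the SIP, $|\cB|\le\mu$, and $\cW$ is a family of at most
$\gp(\kappa)$ $\cB$-positive sets, then some pseudo-intersection of $\cB$
meets every $W\in\cW$ in a set of size $\kappa$.
\end{definition}

\begin{lemma}
\label{step}
Assume $\kappa\le\mu=\mu^{<\kappa}<\gp(\kappa)$ and $H(\mu)$. Let
$\cB=\{B_\delta:\delta<\mu^+\}$ have the SIP, and let $\cW$ be a family of at
most $\gp(\kappa)$ $\cB$-positive sets. Then there is a
$\subseteq^*$-decreasing sequence $\langle A_\delta:\delta<\mu^+\rangle$ with
the SIP such that $A_\delta\subseteq B_\delta$ and every $W\in\cW$ is positive
for it.
\end{lemma}

\begin{proof}
Assume $\kappa\in\cW$, and let $\cF$ be the $\kappa$-complete filter generated
by $\cB$. Fix distinct $z_j\in{}^\kappa2$ for $j<\mu$, and surjections
$e_\delta:\mu\to\delta$ for $0<\delta<\mu^+$.

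Let $K$ be the set of pairs $(\xi,S)$ with $\xi<\kappa$ and
$S\in[{}^\xi2]^{<\kappa}$; it has size $\kappa$. Order it by
$(\xi,S)\le(\xi',S')$ iff $\xi\le\xi'$ and $S=\{z\rest\xi:z\in S'\}$. For
$j<\mu$ and $a\in[\mu]^{<\kappa}$ put
\[K_j=\{(\xi,S):z_j\rest\xi\in S\},\qquad
a^\xi=(\xi,\{z_j\rest\xi:j\in a\}).\]
Each $K_j$ is downward closed. If $j\in a$ then $a^\xi\in K_j$ for all $\xi$,
and if $j\notin a$ then $a^\xi\notin K_j$ for all large $\xi$. For
$T\subseteq\kappa\times K$ let
$T(a)=\{y:(\exists\xi)\,(y,a^\xi)\in T\}$.

By recursion on $\delta<\mu^+$ we choose $T_\delta\subseteq B_\delta\times K$,
upward closed in the second coordinate, such that:
\begin{enumerate}
\item[(a)] $T_\delta(a)\in\cF$ for all $a\in[\mu]^{<\kappa}$;
\item[(b)] if $\delta>0$ and $j<\mu$, then for all large $y$ and all
$n\in K_j$, $(y,n)\in T_\delta$ implies $(y,n)\in T_{e_\delta(j)}$.
\end{enumerate}
Let $T_0=B_0\times K$. For $\delta>0$ put
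$Y_a=B_\delta\cap\bigcap_{j\in a}T_{e_\delta(j)}(a)\in\cF$. Call $(y,n)$ {\em
$j$-good} if $n\notin K_j$ or $(y,n)\in T_{e_\delta(j)}$. This property
persists as $n$ increases. If $y\in Y_a$ and $j<\mu$, then $(y,a^\xi)$ is
$j$-good for all large $\xi$.

On the pairs $(\xi,\varphi)$ with $\xi<\kappa$ and
$\varphi\in[(B_\delta\cap\xi)\times K]^{<\kappa}$, consider these $\mu$
requirements:
\begin{itemize}
\item $(y,a^\xi)\in\varphi$ for all $y\in Y_a\cap\xi$\quad (one for each $a$);
\item all members of $\varphi$ are $j$-good\quad (one for each $j$);
\item $\xi>\eta$\quad (one for each $\eta<\kappa$).
\end{itemize}
Any fewer than $\kappa$ of them can be met at club many $\xi$, by taking the
least $\varphi$ which meets the given requirements of the first kind. So there
is a pseudo-intersection. Let $T_\delta$ be the upward closure of the union of
the sets $\varphi$ occurring in it. Then $Y_a\subseteq T_\delta(a)$, giving
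(a). Fewer than $\kappa$ of these sets contain a pair which is not $j$-good,
and they involve boundedly many $y$. This gives (b).

Now apply $H(\mu)$ on $\kappa\times K$ to the family of all sets
$(\kappa\setminus\eta)\times K_j$. Each $T_\delta\cap(W\times K)$ is positive
for this family: given $a$ and $\eta$, pick
$y\in W\cap T_\delta(a)\setminus\eta$ and use $(y,a^\xi)$ for large $\xi$. We
get a pseudo-intersection $P$ meeting each of these sets in $\kappa$ points.
Let $A_\delta$ be the projection of $P\cap T_\delta$ to $\kappa$. The
projection is $(<\kappa)$-to-one on $P$, so $|A_\delta\cap W|=\kappa$. By (b),
$P\cap T_\delta\subseteq^*T_\alpha$ for $\alpha<\delta$, so
$A_\delta\subseteq^*A_\alpha$. The SIP and positivity follow, as any fewer
than $\kappa$ indices are bounded in $\mu^+$.
\end{proof}

\begin{theorem}
\label{zfc}
If $\gp(\kappa)<\kappa^{+\omega}$, then $\gp(\kappa)=\gt(\kappa)$.
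\end{theorem}

\begin{proof}
Suppose $\gp(\kappa)=\kappa^{+(n+1)}<\gt(\kappa)$, so
$\gp(\kappa)<\gb(\kappa)$. By Hausdorff's formula $\mu^{<\kappa}=\mu$ for all
$\mu=\kappa^{+m}$, $m<\omega$. A family of size $\kappa$ can be replaced by
the decreasing sequence of intersections of its initial segments, so Lemma
\ref{chain} gives $H(\kappa)$. Lemmas \ref{step} and \ref{chain} show that
$H(\mu)$ implies $H(\mu^+)$ when $\mu^+<\gp(\kappa)$. Hence $H(\kappa^{+n})$
holds. Applied to a witness for $\gp(\kappa)$, Lemma \ref{step} now yields a
tower of length $\gp(\kappa)$, a contradiction.
\end{proof}

\section{A game and a forcing notion}
In this section and the next, $\lambda>\kappa$ is a cardinal,
$\Theta=\lambda^+=2^\lambda$, and one of the following holds:
\begin{enumerate}
\item[(I)] $\cf(\lambda)<\kappa$, and $\nu^{<\kappa}<\lambda$ for all
$\nu<\lambda$;
\item[(II)] $\lambda$ is measurable.
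\end{enumerate}
Our forcing adds a subset of $\kappa$ at each coordinate below $\Theta$. The
first $\lambda$ of these sets will witness $\gp(\kappa)\le\lambda$, and the
others will be pseudo-intersections.

\begin{definition}
A {\em stem} $s$ consists of a height $\hgt(s)<\kappa$ and a function, also
called $s$, with domain $\supp(s)\in[\Theta]^{<\kappa}$. We require
$s(\alpha)\subseteq\hgt(s)$ for $\alpha<\lambda$, and
$s(\beta)\in[\kappa]^{<\kappa}$ for $\beta\ge\lambda$. Let $S_\gamma$ be the
set of stems with support contained in $\gamma$. A restriction $s\rest A$
keeps the height of $s$.

A stem $t$ is a {\em widening} of $s$ if $t\rest\supp(s)=s$. We write
$s\sqsubseteq t$ if $\hgt(s)\le\hgt(t)$, $\supp(s)\subseteq\supp(t)$, and on
$\supp(s)$ we have $t(\alpha)\cap\hgt(s)=s(\alpha)$ for $\alpha<\lambda$ and
$s(\beta)\subseteq t(\beta)$ for $\beta\ge\lambda$.
\end{definition}

By the $\Delta$-system lemma, among any $\kappa^+$ stems there are two with a
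common widening.

By recursion on $\gamma\in[\lambda,\Theta]$ we define a game $\cG_\gamma$ and
a forcing notion $\bbP_\gamma$. For $\gamma<\Theta$ we also choose a cardinal
$\nu_\gamma\le\lambda$ and $\bbP_\gamma$-names
$\langle\dot A_{\gamma,i}:i<\nu_\gamma\rangle$ for a sequence of subsets of
$\kappa$ with the SIP. We call $\gamma$ {\em short} if $\nu_\gamma<\lambda$,
and {\em long} otherwise. Long coordinates occur only in case (II), and their
sequences must be forced to be $\subseteq^*$-decreasing. The names are
specified at the end of the section. The word ``secures'' in the next
definition is explained in Definition \ref{forcing}, and is applied only to
earlier stages of the recursion.

\begin{definition}
For $s\in S_\gamma$, the game $\cG_\gamma(s)$ is played by Runner and Guard in
$\kappa$ rounds. There is a current stem, initially $s$, and a set of {\em
pending} coordinates, initially empty. The {\em ceiling} is the least pending
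coordinate, or $\gamma$ if nothing is pending. A widening, possibly trivial,
may add only coordinates below the ceiling.

In each round Runner widens the stem. Guard then widens it and {\em announces}
fewer than $\kappa$ ordinals below $\lambda$. Runner widens it again,
obtaining a stem $t$. If nothing is pending, $t$ is called an {\em outcome}.
Finally Runner takes one of four actions.
\begin{itemize}
\item He {\em passes}.
\item He {\em writes} $y=\hgt(t)$. That is, he raises the height to $y+1$ and
adds $y$ to $t(\alpha)$ for any $\alpha\in\supp(t)\cap\lambda$ he likes.
\item In a nonzero limit round only, he may {\em open} a coordinate
$\beta\in\supp(t)\setminus\lambda$ below the ceiling, choosing some
$k<\kappa$. Then $\beta$ becomes pending with the {\em promise} $(I,k)$, where
$I$ is the set of ordinals below $\nu_\beta$ announced in earlier rounds. If
$\beta$ is long, $t\rest\beta$ must secure the statement
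\[{\rm coh}_\beta(I,k):\qquad \dot A_{\beta,j}\setminus k\subseteq
\dot A_{\beta,i}\ \mbox{ for all }i<j\mbox{ in }I.\]
\item He {\em closes} the least pending coordinate $\beta$, which then ceases
to be pending. Let $(I,k)$ be its promise. He either leaves the stem
unchanged, or adds to $t(\beta)$ one $x\in[k,\kappa)$ such that $t\rest\beta$
secures ``$x\in\bigcap_{i\in I}\dot A_{\beta,i}$''.
\end{itemize}
A limit round begins with the $\sqsubseteq$-supremum of the earlier stems. A
coordinate is then pending if some earlier opening of it has not been followed
by its closing.
\end{definition}

The pending coordinates were opened in decreasing order, so there are only
finitely many.

\begin{definition}
\label{forcing}
\begin{enumerate}
\item A {\em strategy} always means a strategy for Guard. In case (II) we also
require it to be {\em bounded}: its announcements, in all plays, lie below a
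single ordinal less than $\lambda$.
\item A stem $s$ {\em rejects} a set $E$ (in $\cG_\gamma$) if some strategy in
$\cG_\gamma(s)$ has no outcome in $E$.
\item A set $T\subseteq S_\gamma$ is {\em stable} if it is closed under
widening in $S_\gamma$ and each of its members rejects $S_\gamma\setminus T$.
A {\em strategy for $T$} is one whose outcomes all lie in $T$.
\item $\bbP_\gamma$ consists of the stable sets having a $\sqsubseteq$-least
element, called the {\em root}.
\item A stem in $S_\gamma$ {\em secures} a statement $\psi$ of the forcing
language of $\bbP_\gamma$ if it rejects the set of roots of conditions forcing
$\neg\psi$.
\end{enumerate}
\end{definition}

The following ways of using strategies are immediate from the rules.

\begin{observation}
\label{strat}
\begin{enumerate}
\item Consider a partial play of $\cG_\gamma(s)$ according to $\sigma$. If a
round begins with stem $t$ and nothing pending, then continuing $\sigma$ gives
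a strategy in $\cG_\gamma(t)$ whose outcomes are outcomes of $\sigma$. If
$\beta$ has just been opened at the stem $u$, then continuing $\sigma$ while
$\beta$ is pending gives a strategy in $\cG_\beta(u\rest\beta)$. In both cases
Guard repeats his old announcements in the new round $0$.
\item Let $\beta\le\gamma$. Start at a non-limit round of $\cG_\gamma$ in
which no coordinate below $\beta$ is pending, restrict the stems to $\beta$,
and read openings and closings of coordinates $\ge\beta$ as passes. The result
is a play of $\cG_\beta$, in which Guard can {\em follow} a given strategy.
\item Guard can follow fewer than $\kappa$ strategies at once, starting them
at various non-limit rounds. He consults them in turn and plays the union of
their widenings and of their announcements. Each of them ascribes the
widenings of the others to Runner. Each sees smaller promises, for which
Runner's actions remain legal.
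\end{enumerate}
\end{observation}

In case (II), when the strategies followed depend on the play, we shall have
to check that they have a common bound.

\begin{lemma}
\label{basic}
\begin{enumerate}
\item The outcomes of a strategy form a nonempty stable set. An intersection
of fewer than $\kappa$ stable sets is stable. If $T$ is stable and $t\in T$,
then $T_t=\{u\in T:t\sqsubseteq u\}$ is a condition.
\item Two conditions are compatible iff they intersect, and $\bbP_\gamma$ is
$\kappa^+$-cc.
\item If $s$ rejects $E$, so does every widening of $s$. If every widening of
$s$ has a widening which rejects $E$, then $s$ rejects $E$.
\item Let $\lambda\le\beta\le\gamma$. For $E\subseteq S_\beta$ put
$E^\uparrow=\{t\in S_\gamma:t\rest\beta\in E\}$. Then $s$ rejects $E^\uparrow$
in $\cG_\gamma$ iff $s\rest\beta$ rejects $E$ in $\cG_\beta$, and the
strategies can be taken with the same bound. The map $T\mapsto T^\uparrow$ is
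a complete embedding of $\bbP_\beta$ into $\bbP_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The last widening before an outcome is arbitrary, and after an outcome
Runner may pass. So the first assertion follows from \ref{strat}(1). For the
others use \ref{strat}(3) and the fact that all outcomes in $\cG_\gamma(t)$
are $\sqsupseteq t$.

(2) If $t\in T\cap T'$, then $(T\cap T')_t$ is stronger than both. A common
widening of the two roots is such a $t$.

(3) A widening of $s$ can be regarded as part of Runner's first move. For the
second assertion take a maximal family $\cA$ of widenings of $s$ which reject
$E$ and no two of which have a common widening. Then $|\cA|\le\kappa$. Fix a
witnessing strategy for each member of $\cA$. After Runner's first move Guard
can widen the stem to a widening of a member of $\cA$, and then use its
strategy. At most $\kappa$ strategies are involved, so in case (II) they have
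a common bound.

(4) One direction is \ref{strat}(2). Conversely, let $\sigma$ be a strategy in
$\cG_\gamma(s)$. Guard plays $\cG_\beta(s\rest\beta)$ by copying Runner's
moves into an auxiliary play of $\cG_\gamma(s)$, and returning the
announcements of $\sigma$ and the restrictions of its widenings. Every outcome
is then the restriction of an outcome of $\sigma$.

So $T\mapsto T^\uparrow$ maps conditions to conditions, and by (2) it
preserves order and incompatibility. Let $\cA$ be a maximal antichain of
$\bbP_\beta$. If some $T\in\bbP_\gamma$ were disjoint from
$(\bigcup\cA)^\uparrow$, the restriction of its root would reject
$\bigcup\cA$. By (1) some condition of $\bbP_\beta$ would be disjoint from
$\bigcup\cA$, which is impossible.
\end{proof}

Call $N\prec H(\chi)$ {\em suitable} if it is closed under sequences of length
$<\kappa$, includes $\kappa\cup\{\kappa,\lambda\}$, and has the construction
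up to the stage under discussion as an element.

\begin{lemma}
\label{local}
\begin{enumerate}
\item If $N$ is suitable and $E\in N$, then $s$ rejects $E$ iff $s\rest N$
does.
\item In case (II), for each $E$ there is an ordinal below $\lambda$ such that
every stem which rejects $E$ does so by a strategy with that bound.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) One direction is \ref{basic}(3). Suppose that $s\rest N$, which belongs to
$N$, does not reject $E$. By \ref{basic}(3) it has a widening $u$ no widening
of which rejects $E$. By elementarity we may take $u\in N$, and then
$\supp(u)\subseteq N$. So $u$ and $s$ have a common widening, and hence $s$
does not reject $E$.

(2) Take $N$ of size $\kappa$ in (1). There are only $\kappa$ stems
$s\rest N$, and a strategy for $s\rest N$ serves for $s$.
\end{proof}

\begin{lemma}
\label{secure}
\begin{enumerate}
\item Every member of a condition forcing $\psi$ secures $\psi$.
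\item If $\sigma$ witnesses that a stem secures $\psi$, then every outcome of
$\sigma$ secures $\psi$.
\item A stem which secures each of fewer than $\kappa$ statements secures
every forced consequence of their conjunction.
\end{enumerate}
\end{lemma}

\begin{proof}
A condition forcing $\psi$ contains no root of a condition forcing $\neg\psi$,
by \ref{basic}(2). This gives (1), and (2) holds by \ref{basic}(1). For (3)
follow all the witnessing strategies. Any condition consisting of outcomes
forces all the given statements, since no stronger condition forces the
negation of one of them. So no outcome is the root of a condition forcing the
negation of a consequence.
\end{proof}

\begin{lemma}
\label{dist}
\begin{enumerate}
\item $\bbP_\gamma$ adds no sequences of ordinals of length $<\kappa$. Hence
it preserves cofinalities.
\item Up to forcing equivalence, $\bbP_\gamma$ has at most $\lambda^+$
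conditions, and every condition of $\bbP_\Theta$ comes from some $\bbP_\beta$
with $\beta<\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T$ be a condition and let $D_j$, $j<\rho<\kappa$, be open dense. We
build one partial play from the root of $T$, in which Guard follows a strategy
for $T$. At stage $j$ nothing is pending. The outcomes of all continuations,
with Guard following the strategies adopted so far, include a condition
$T^j\in D_j$. Continue the play until the root of $T^j$ is the outcome. Runner
passes, and Guard starts to follow a strategy for $T^j$ as well. After $\rho$
stages, the outcomes of all continuations include a condition contained in $T$
and in every $T^j$. For cofinalities use also \ref{basic}(2).

(2) Let $T$ have root $s$, and let $T^*$ be the set of $t\sqsupseteq s$ which
reject $S_\gamma\setminus T$. It is a condition including $T$. A condition
which meets $T^*$ also meets $T$, as we see by following two strategies. So
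$T$ and $T^*$ are equivalent. Take a suitable $N\ni T$ of size $\kappa$. By
\ref{local}(1), $t\in T^*$ iff $t\rest N\in T^*$. Thus $T^*$ is determined by
$N\cap\gamma$ and $T^*\cap N$, for which there are at most
$(\lambda^+)^\kappa=\lambda^+$ possibilities. If $\gamma=\Theta$ and
$\sup(N\cap\Theta)<\beta<\Theta$, then $T^*=(T^*\cap S_\beta)^\uparrow$, and
$T^*\cap S_\beta\in\bbP_\beta$ by \ref{basic}(4).
\end{proof}

For $\gamma<\Theta$ let $\dot B_\gamma$ name the union of the sets
$s(\gamma)$, as $s$ ranges over the roots of conditions in the generic filter.
If $\alpha\in\supp(s)\cap\lambda$, a condition with root $s$ forces
$\dot B_\alpha\cap\hgt(s)=s(\alpha)$.

\begin{lemma}
\label{generic}
It is forced that $\{\dot B_\alpha:\alpha<\lambda\}$ has the SIP, and that
$\dot B_\gamma$ is a pseudo-intersection of
$\{\dot A_{\gamma,i}:i<\nu_\gamma\}$ for every $\gamma\in[\lambda,\Theta)$.
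\end{lemma}

\begin{proof}
Against a strategy for any given condition, Runner can put any
$a\in[\lambda]^{<\kappa}$ into the support and write arbitrarily large
ordinals into all coordinates of $a$. With \ref{dist}(1), this proves the
first assertion. For the second, work in $\bbP_{\gamma+1}$. Let $T$ be a
condition with root $s$, where we may assume $\gamma\in\supp(s)$. In both
arguments below Guard follows a strategy for $T$.
\smallskip

{\em $\dot B_\gamma$ is unbounded.} First we reach a round in which $\gamma$
can be opened. If $\gamma$ is short, Runner passes $\omega$ times. If $\gamma$
is long, we use $\omega$ stages as in \ref{dist}(1). At stage $n$ let $I_n$ be
the set of ordinals announced so far. It is forced that
${\rm coh}_\gamma(I_n,k)$ holds for some $k<\kappa$. So, by \ref{basic}(4),
Runner can reach an outcome in $R_n^\uparrow$, where $R_n\in\bbP_\gamma$
forces ${\rm coh}_\gamma(I_n,k_n)$ for some $k_n$. He passes, and Guard starts
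to follow a strategy for $R_n$. In the limit round after these stages, the
restriction of the stem to $\gamma$ lies in every $R_n$. By \ref{secure} it
secures ${\rm coh}_\gamma(\bigcup_nI_n,\sup_nk_n)$, as required.

Now Runner opens $\gamma$, with some promise $(I,k)$, and Guard's play gives a
strategy in $\cG_\gamma$. By the SIP, its outcomes include a condition forcing
$x\in\bigcap_{i\in I}\dot A_{\gamma,i}$ for some $x\ge k$, as large as we
wish. Runner reaches the root of that condition and closes $\gamma$, adding
$x$. The next outcome $t$ lies in $T$, and $T_t$ forces $x\in\dot B_\gamma$.
\smallskip

{\em $\dot B_\gamma\subseteq^*\dot A_{\gamma,i}$.} Guard announces $i$ in
round $0$. Whenever Runner closes $\gamma$ and adds some $x$, the restriction
of the stem to $\gamma$ secures ``$x\in\dot A_{\gamma,i}$'', and Guard starts
to follow a strategy witnessing this. Only $\kappa$ statements are involved,
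so in case (II) we get a common bound from \ref{local}(2).

Any condition consisting of outcomes forces
$\dot B_\gamma\setminus s(\gamma)\subseteq\dot A_{\gamma,i}$. Otherwise, by
\ref{basic}(4), there would be an outcome $t$ and an
$x\in t(\gamma)\setminus s(\gamma)$ such that $t\rest\gamma$ lies in a
condition $R\in\bbP_\gamma$ forcing $x\notin\dot A_{\gamma,i}$. Then
$t\rest\gamma$ is the root of $R_{t\rest\gamma}$, contrary to the strategy
started when $x$ was added.
\end{proof}

It remains to choose the names. By \ref{basic}(2) and \ref{dist}(2), each
$\bbP_\gamma$ has, up to equivalence, at most $(\lambda^+)^\lambda=\lambda^+$
names for sequences of at most $\lambda$ subsets of $\kappa$. Every such
sequence in the extension by $\bbP_\Theta$ appears at a stage below $\Theta$.
By \ref{dist}(1), the SIP is absolute between these extensions. So the usual
bookkeeping, with a name replaced by the constant sequence $\kappa$ where it
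is not of the required kind, arranges that the sequences
$\langle\dot A_{\gamma,i}:i<\nu_\gamma\rangle$ list
\begin{itemize}
\item all families of size $<\lambda$ with the SIP, and
\item in case (II), all $\subseteq^*$-decreasing $\lambda$-sequences with the
SIP.
\end{itemize}
By Lemma \ref{generic} there are then no towers of regular length
$\le\lambda$, and we obtain:

\begin{corollary}
\label{lower}
$\bbP_\Theta$ forces $\gp(\kappa)\ge\lambda$ and
$\gt(\kappa)=2^\kappa=\lambda^+$.
\end{corollary}

\section{The witness survives}
We now show that $\{\dot B_\alpha:\alpha<\lambda\}$ has no
pseudo-intersection. Fix a $\bbP_\Theta$-name $\dot X$ for an unbounded subset
of $\kappa$. We choose a family $\cN$ of suitable models, a model $M_0\in\cN$
containing $\dot X$, and sets $C\subseteq\Theta$ and
$Z\in[\lambda]^{<\kappa}$.

In case (I), let $\cN=\{M_j:j<\cf(\lambda)\}$ be an increasing chain of
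suitable models of size $<\lambda$, such that every ordinal below $\lambda$ is
a subset of one of them. Let $C=\Theta\cap\bigcup\cN$, and let $Z$ consist of
one point of $\lambda\setminus M_j$ for each $j$.

In case (II), let $U$ be a normal ultrafilter on $\lambda$. Take a suitable
$M_0\ni U$ of size $<\lambda$ with $M_0\cap\lambda\in\lambda$. Let
$C=\Theta\cap M_0$, and let $Z$ consist of one point of
$\lambda\setminus M_0$. Let $\cN$ be the family of all suitable
$N\supseteq M_0$ of size $<\lambda$ which omit this point.

\begin{observation}
\label{models}
Let $N\in\cN$.
\begin{enumerate}
\item $Z\not\subseteq N$.
\item If $\beta\in C$ is short, some $N'\in\cN$ includes
$N\cup\{\beta\}\cup\nu_\beta$ and satisfies $N'\cap\Theta\subseteq N\cup C$.
In case (II) we may take $N'=N$.
\item In case (II) there are $H_N\in U$ and models $N[i]\in\cN$ for
$i\in H_N$, such that $N\cup\{i\}\subseteq N[i]$, and $N[i]\cap N[j]=N$ for
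$i\ne j$.
\end{enumerate}
\end{observation}

\begin{proof}
Only (3) needs an argument. For $i\in\bigcap(U\cap N)$ let $N[i]$ be the set
of values $f(i)$, for functions $f\in N$ with domain $\lambda$. By the
Tarski--Vaught test $N[i]\prec H(\chi)$. It includes $N\cup\{i\}$, and it is
closed under sequences of length $<\kappa$ because $N$ is.

Suppose $i<j$ and $f(i)=g(j)$. By Rowbottom's theorem, some $A\in U\cap N$ is
homogeneous for the partition of pairs $\xi<\xi'$ according to whether
$f(\xi)=g(\xi')$. As $i,j\in A$, equality holds for all pairs from $A$. So $f$
is constant on $A$, and $f(i)\in N$. Finally, discard the index $i$, if there
is one, for which $Z\subseteq N[i]$.
\end{proof}

A {\em $\gamma$-task} is a sequence $\bar E=\langle E_y:y<\kappa\rangle$ of
subsets of $S_\Theta$, such that the members of $E_y$ have height $>y$, and
whether $t\in E_y$ depends only on $t\rest\gamma$. By \ref{basic}(4), a stem
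in $S_\gamma$ rejects $E_y$ in $\cG_\gamma$ iff it does so in $\cG_\Theta$.
Below, rejection refers to $\cG_\Theta$, and we pass between the games without
comment.

The next lemma is the core of the proof. Roughly, if Guard can avoid $E_y$
whenever $y$ is missing from a coordinate in $Z$, then he can avoid $E_y$
altogether. In case (I) the sets $F$ below play no role, since every model in
$\cN$ is disjoint from them.

\begin{lemma}
\label{key}
Let $\lambda\le\gamma\le\Theta$, $s\in S_\gamma$ and $Z\subseteq\supp(s)$. Let
$|W|<\kappa$, and for $w\in W$ let $N_w\in\cN$ and let $\bar E^w\in N_w$ be a
$\gamma$-task. Assume that $\sigma$ is a strategy in $\cG_\gamma(s)$ such that
\begin{enumerate}
\item[(a)] if $t$ is an outcome, $w\in W$, $y\ge\hgt(s)$ and $t\in E^w_y$,
then $y\in t(\alpha)$ for all $\alpha\in Z$.
\end{enumerate}
Then there is a strategy in $\cG_\gamma(s)$ such that
\begin{enumerate}
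\item[(b)] if $t$ is an outcome and $y\ge\hgt(s)$, then for some finite
$F\subseteq\Theta\setminus C$ we have $t\notin E^w_y$ whenever
$N_w\cap F=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\gamma$. Continuing $\sigma$ as in \ref{strat}(1), we get
from (a):
\begin{enumerate}
\item[$(*)_1$] Suppose a play according to $\sigma$ begins a round with stem
$t$ and nothing pending. If $\hgt(s)\le y<\hgt(t)$ and $y\notin t(\alpha)$ for
some $\alpha\in Z$, then $t$ rejects $E^w_y$ for every $w$.
\end{enumerate}
In case (II), fix distinct ordinals $i_m\in\bigcap_{w\in W}H_{N_w}$, for
$m<\omega$, above all announcements of $\sigma$.

The new strategy is as follows. Guard follows $\sigma$, and in case (II) he
announces all the $i_m$ in round $0$. Whenever a coordinate is opened while
nothing else is pending, he also follows an {\em inner strategy}, defined
below, until that coordinate is closed. Whenever a successor round begins with
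stem $t$ and nothing pending, he starts to follow a strategy avoiding $E^w_y$,
for every $w\in W$ and $y<\hgt(t)$ such that $t$ rejects $E^w_y$. To obtain
(b) it suffices to prove:
\begin{enumerate}
\item[$(*)_2$] Suppose $y$ is written in some round, and $t$ is the stem at
the beginning of the first later round with nothing pending (necessarily a
successor round). Then for some finite $F\subseteq\Theta\setminus C$, the stem
$t$ rejects $E^w_y$ whenever $N_w\cap F=\emptyset$.
\end{enumerate}

Suppose first that nothing was pending when $y$ was written. Given $w$, choose
$\alpha\in Z\setminus N_w$. Runner could have made the same move except for
leaving $y$ out of the coordinate $\alpha$. By $(*)_1$ the resulting stem
rejects $E^w_y$. It has the same restriction to $N_w$ as $t$, so $t$ rejects
$E^w_y$ by \ref{local}(1). Thus $F=\emptyset$ works.
\medskip

\noindent{\em The inner tasks.} Now suppose that $\beta$ is opened at a stem
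$u$, with promise $(I,k)$, while nothing else is pending. Until $\beta$ is
closed, the entries of the stem at coordinates $\ge\beta$ are those of $u$. We
define an index set $V$. To each $v\in V$ we attach an index $w\in W$, a model
$N'_v\in\cN$ including $N_w$, and, if $\beta\in C$, a set $J_v\subseteq I$
which belongs to $N'_v$.
\begin{enumerate}
\item[(i)] If $\beta\notin C$, let $V=\{w\in W:\beta\notin N_w\}$, and for
$v=w$ let $N'_v=N_w$.
\item[(ii)] If $\beta\in C$ is short, let $V=W$. For $v=w$ obtain $N'_v$ from
$N_w$ by \ref{models}(2), and let $J_v=I$.
\item[(iii)] If $\beta\in C$ is long, let $V=W\times\omega$. For $v=(w,m)$ let
$N'_v=N_w[i_m]$ and $J_v=\{i_m\}$.
\end{enumerate}
For a stem $r$, let $r^v$ be the stem of height $\hgt(r)$ which agrees with
$r$ below $\beta$, and with $u\rest N'_v$ from $\beta$ on. Let $D^v_y$ be the
set of stems $r$ of height $>y$ such that
\begin{itemize}
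\item in (i): $r^v$ does not reject $E^w_y$;
\item in (ii) and (iii): some closing of $\beta$ at $r^v$, legal for the
promise $(J_v,k)$, gives a stem which does not reject $E^w_y$.
\end{itemize}
Each $\bar D^v$ is a $\beta$-task, and $\bar D^v\in N'_v$. In (ii) and (iii)
this is because all parameters of the definition belong to $N'_v$. In (i) the
only missing parameter is $\beta$. By \ref{local}(1), replacing $\beta$ in the
definition of $r^v$ by the least ordinal of $N'_v$ above $\beta$ does not
change $D^v_y$.
\medskip

\noindent{\em They satisfy} (a). In the play as seen by $\sigma$, the
coordinate $\beta$ has a promise $(I_\sigma,k)$ with $I_\sigma\subseteq I$.
Let $\sigma'$ be the strategy in $\cG_\beta(u\rest\beta)$ obtained by
continuing $\sigma$. In (iii), let $\sigma'$ also follow a strategy witnessing
that $u\rest\beta$ secures ${\rm coh}_\beta(I,k)$.

Suppose that an outcome $r$ of $\sigma'$ lies in $D^v_y$, where
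$y\ge\hgt(u)$, and that $y\notin r(\alpha)$ for some $\alpha\in Z$. At this
point of the corresponding play according to $\sigma$, let Runner close
$\beta$. In (i) he adds nothing. In (ii) and (iii) he uses a closing which
witnesses $r\in D^v_y$.

This closing is legal for $(I_\sigma,k)$. Only (iii) needs checking, when some
$x\ge k$ is added. There $r$ secures ``$x\in\dot A_{\beta,i_m}$'', and by
\ref{secure}(2) it secures ${\rm coh}_\beta(I,k)$. Since $i_m\in I$ is above
$I_\sigma$, it secures ``$x\in\bigcap_{i\in I_\sigma}\dot A_{\beta,i}$'' by
\ref{secure}(3).

By $(*)_1$, the resulting stem rejects $E^w_y$. But it has the same
restriction to $N'_v$ as a stem which, by the definition of $D^v_y$, does not
reject $E^w_y$. This contradicts \ref{local}(1).

So the induction hypothesis applies to $\beta$, $u\rest\beta$ and
$\langle N'_v,\bar D^v:v\in V\rangle$. The inner strategy is one satisfying
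(b) for these data.
\medskip

\noindent{\em Proof of $(*)_2$.} Let $y$ be written while $\beta$ is pending,
and let $t$ be the stem just after $\beta$ is closed. Then $r=t\rest\beta$ is
an outcome of the inner strategy and $\hgt(u)\le y<\hgt(r)$. Take a finite
$F'\subseteq\Theta\setminus C$ such that $r\notin D^v_y$ whenever
$N'_v\cap F'=\emptyset$.

For any such $v$, with attached index $w$, the stem $t$ rejects $E^w_y$.
Indeed, in (i) the stems $t$ and $r^v$ agree on $N'_v$. In (ii) and (iii) the
closing actually made is legal for $(J_v,k)$, and its result at $r^v$ agrees
with $t$ on $N'_v$. In either case \ref{local}(1) applies.

It remains to choose $F$ so that every $w$ with $N_w\cap F=\emptyset$ is
attached to such a $v$. In (i) take $F=F'\cup\{\beta\}$. In (ii) take $F=F'$,
since $N'_v\cap F'=N_w\cap F'$. In (iii) take $F=F'$ again: if $N_w$ misses
$F'$, then by \ref{models}(3) so does $N_w[i_m]$ for all but finitely many
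$m$.
\medskip

\noindent{\em Boundedness.} In case (II) we must still find a common bound for
the strategies followed. An inner strategy is needed only to reject the set of
stems violating (b) for the inner data. This set is determined by $\hgt(u)$
and $\langle N'_v,\bar D^v:v\in V\rangle$. Each $N'_v$ is one of the fixed
models $N_w$ or $N_w[i_m]$, and $\bar D^v\in N'_v$. As $\lambda$ is
inaccessible, fewer than $\lambda$ such sets occur in all plays. There are
also at most $\kappa$ sets $E^w_y$. So \ref{local}(2) and \ref{basic}(4) let
us choose all the strategies with a common bound.
\end{proof}

\begin{theorem}
\label{main}
Let $\aleph_0<\kappa=\kappa^{<\kappa}<\lambda$ and $2^\lambda=\lambda^+$.
Assume either that $\cf(\lambda)<\kappa$ and $\nu^{<\kappa}<\lambda$ for all
$\nu<\lambda$, or that $\lambda$ is measurable. Then some $\kappa^+$-cc
forcing notion which adds no sequences of ordinals of length $<\kappa$ forces
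\[\gp(\kappa)=\lambda<\gt(\kappa)=2^\kappa=\lambda^+.\]
\end{theorem}

\begin{proof}
We use $\bbP_\Theta$. By Lemmas \ref{basic}, \ref{dist}, \ref{generic} and
Corollary \ref{lower}, it suffices to show that no condition $T$ forces
$\dot X\subseteq^*\dot B_\alpha$ for all $\alpha\in Z$. Suppose $T$ does. As
$|Z|<\kappa$, we may strengthen $T$ so that its root $s$ satisfies
$Z\subseteq\supp(s)$, and $T$ forces
$\dot X\setminus\hgt(s)\subseteq\dot B_\alpha$ for all $\alpha\in Z$.

Let $E_y$ be the set of stems of height $>y$ which are roots of conditions
forcing $y\in\dot X$. Then $\bar E\in M_0$ is a $\Theta$-task. If
$t\in T\cap E_y$ and $y\ge\hgt(s)$, then some condition contained in $T$ has
root $t$ and forces $y\in\dot X$. Hence $y\in t(\alpha)$ for all
$\alpha\in Z$. So a strategy for $T$ satisfies \ref{key}(a) for the single
pair $(M_0,\bar E)$.

Since $M_0\cap\Theta\subseteq C$, Lemma \ref{key} gives a strategy with no
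outcome in $\bigcup_{y\ge\hgt(s)}E_y$. Its outcomes include a condition. As
$\dot X$ is forced to be unbounded, some stronger condition forces
$y\in\dot X$ for some $y\ge\hgt(s)$, and we may take its root to have height
$>y$. This root is an outcome in $E_y$, a contradiction.
\end{proof}

\begin{remark}
The example with $\gp(\kappa)$ regular uses a measurable cardinal. We do not
know whether a large cardinal is needed for this, nor whether
$\gp(\kappa)<\gt(\kappa)$ is possible when $\gp(\kappa)$ is a successor
cardinal. By Theorem \ref{zfc} the first candidate is $\kappa^{+\omega+1}$.
\end{remark}

\begin{corollary}
Assume GCH and let $\kappa$ be regular and uncountable. In some cofinality
preserving extension, $\kappa^{<\kappa}=\kappa$ and
\[\gp(\kappa)=\kappa^{+\omega}<\gt(\kappa)=\kappa^{+\omega+1}.\]
Thus $\kappa^{+\omega}$ is the least value of $\gp(\kappa)$ consistent with
$\kappa^{<\kappa}=\kappa$ and $\gp(\kappa)<\gt(\kappa)$.
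\end{corollary}

\begin{thebibliography}{9}

\bibitem{BaDo}
J.~E. Baumgartner and P.~Dordal, {\em Adjoining dominating functions},
J. Symbolic Logic {\bf 50} (1985), 94--101.

\bibitem{BFFM}
A.~D. Brooke-Taylor, V.~Fischer, S.~D. Friedman and D.~C. Montoya, {\em
Cardinal characteristics at $\kappa$ in a small ${\mathfrak u}(\kappa)$
model}, Ann. Pure Appl. Logic {\bf 168} (2017), 37--49; arXiv:1511.02687.

\bibitem{FMSS}
V.~Fischer, D.~C. Montoya, J.~Schilhan and D.~T. Soukup, {\em Towers and gaps
at uncountable cardinals}, Fund. Math. {\bf 257} (2022), 141--166;
arXiv:1906.00843.

\bibitem{GaHa}
F.~Galvin and A.~Hajnal, {\em Inequalities for cardinal powers},
Ann. of Math. {\bf 101} (1975), 491--498.

\bibitem{Ga}
S.~Garti, {\em Pity on $\lambda$}, arXiv:1103.1947.

\bibitem{MaSh}
M.~Malliaris and S.~Shelah, {\em Cofinality spectrum theorems in model theory,
set theory, and general topology}, J. Amer. Math. Soc. {\bf 29} (2016),
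237--297.

\bibitem{Ro48}
F.~Rothberger, {\em On some problems of Hausdorff and of Sierpi\'nski},
Fund. Math. {\bf 35} (1948), 29--46.

\bibitem{Sh885}
S.~Shelah, {\em A comment on ``$\gp<\gt$''}, Canad. Math. Bull. {\bf 52}
(2009), 303--314; arXiv:math/0404220.

\end{thebibliography}

\end{document}
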